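\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\begin{center}
{\LARGE BROWNIAN LOOPS, WICK SQUARES\\[2mm] AND SIGN CLUSTERS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

This article identifies the information which is lost when the planar Gaussian free field is squared. Le Jan \cite{LJ} showed that the occupation field of a Poisson process of Markov loops has the law of half the squared modulus of a Gaussian field. The field is complex at intensity $1$ and real at intensity $\frac12$. For planar Brownian motion the identity holds between the centered occupation field and half the Wick square.

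This identity in law has since been turned into a coupling. At intensity $\frac12$, the free field is obtained by giving independent signs to the clusters of loops (cf.\ \cite{Lu1} for cable systems and \cite{QW,ALS1,ALS,JLQ} for the plane). The closures of the clusters determine the Wick square (see also \cite{Lu3}). On a cable system the converse is obvious, since the clusters are the components of the set where the square is positive. In the plane the Wick square has neither values nor a sign. Whether it determines the clusters was asked by Werner \cite[Open question B]{We}.

We prove that it does (Theorem \ref{main}). The free field is thus in measurable bijection with a pair made of the occupation field and an independent sequence of coin tosses. This gives the conditional law of the field given its Wick square, and the density in Dynkin's isomorphism. We also show that the occupation field determines the closed clusters at every intensity (Theorem \ref{all}). Closures cannot be omitted: by \cite{LQW}, at intensity $\frac12$ the set of visited points is not a function of the occupation field.

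We begin with an inequality for Markov chains on finite spaces, derived from random currents. We then apply it to the trace of Brownian motion on a sparse family of very small discs. These discs are numerous enough to detect the intersections of loops, but so few that the modulus of the field on them tells no more than the Wick square.

\section{Markov loops on finite spaces}\label{finite}

\subsection{Energy, bridges and loops}

Let $X$ be a finite set with conductances $C_{x,y}=C_{y,x}\geq0$, $C_{x,x}=0$, and a killing measure $\kappa\geq0$. Set $\lambda_x=\kappa_x+\sum_yC_{x,y}$ and $P^x_y=C_{x,y}/\lambda_x$, and let $M_\lambda$ be the diagonal matrix defined by $\lambda$. We assume that $M_\lambda-C$ is positive definite. Its inverse $G_X$ is the covariance of a real centered Gaussian field $\xi$.

Only discrete paths are needed. The bridge measure $\mu^{x,y}$ gives the weight $P^{x_0}_{x_1}\cdots P^{x_{k-1}}_{x_k}/\lambda_y$ to a path from $x_0=x$ to $x_k=y$, $k\geq0$. Its mass is $G_X^{x,y}$. The loop measure $\mu_X$ is induced by the weights $\frac1kP^{x_1}_{x_2}\cdots P^{x_k}_{x_1}$ on based loops, $k\geq2$. We denote by $\LL_{1/2}$ the Poisson process of intensity $\frac12\mu_X$. For $h\geq0$ we write
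\[
\xi(h)=\sum h_x\xi^x,\qquad \mu^h=\sum h_xh_y\mu^{x,y},\qquad G_X(h,h)=\sum h_xh_yG_X^{x,y}.
\]

A \textsl{chain} is a finite sequence of paths or loops in which consecutive terms have a common point. Let $J_X(h)$ be the mass, under $\mu^h(d\gamma)\mu^h(d\gamma')\PP(d\LL_{1/2})$, of the event that there is a chain from $\gamma$ to $\gamma'$ whose intermediate terms, if any, belong to $\LL_{1/2}$.

\subsection{Conditioning on the square}

Denote by $\langle\cdot\rangle$ the conditional expectation given $|\xi|$. Conditionally, the signs of $\xi$ form an Ising model with couplings $\beta_{x,y}=C_{x,y}|\xi^x\xi^y|$. We combine Aizenman's computation of its four point function \cite{Ai} with the relation between currents and loops (cf.\ \cite{LuW}).

A current $m$ assigns a nonnegative integer to each non oriented link $e$. Let $\partial m$ be the set of points of odd degree. Set $\omega(m)=\prod_e\beta_e^{m_e}/m_e!$ and $\mathcal Z^A=\sum_{\partial m=A}\omega(m)$. Fix four points $x_1,\dots,x_4$, not necessarily distinct. Write $\xi_j=\xi^{x_j}$ and $A=\{x_1\}\triangle\cdots\triangle\{x_4\}$. Expanding the Ising weight shows that the measure
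\[
\rho(m)=|\xi_1\xi_2\xi_3\xi_4|\,1_{\{\partial m=A\}}\,\omega(m)/\mathcal Z^\emptyset
\]
has mass $\langle\xi_1\xi_2\xi_3\xi_4\rangle$. The switching lemma \cite{GHS,Ai} states that, for $B=\{x_j\}\triangle\{x_4\}$,
\[
\mathcal Z^{A\triangle B}\mathcal Z^{B}=\sum_{\partial m=A,\ \partial m'=\emptyset}\omega(m)\omega(m')1_{\{m+m'\text{ connects }x_j\text{ to }x_4\}}.
\]
Sum over $j=1,2,3$. By parity, either one or three of the indicators equal $1$. All three do if $m$ alone connects the four points. Hence
\begin{equation}\label{switch}
\sum_{\text{pairings}}\langle\xi_i\xi_j\rangle\langle\xi_k\xi_l\rangle\geq\langle\xi_1\xi_2\xi_3\xi_4\rangle+2\rho(m\text{ connects the four points}).
\end{equation}

To identify the averaged measure $\E\rho$, take $s_e\in[0,1]$ and let $G_s$ be the Green function for the conductances $s_eC_e$ and the same $\lambda$. By Wick's formula,
\begin{align*}
\E\sum_m\rho(m)\prod_es_e^{m_e}
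&=\E\Big(\xi_1\xi_2\xi_3\xi_4\exp\sum_{e=\{x,y\}}(s_e-1)C_e\xi^x\xi^y\Big)\\
&=\Big(\frac{\det G_s}{\det G_X}\Big)^{1/2}\sum_{\text{pairings}}G_s^{x_i,x_j}G_s^{x_k,x_l}.
\end{align*}
The first factor is the generating function of the numbers of traversals of the links by $\LL_{1/2}$, and $G_s^{x,y}$ is the corresponding function for $\mu^{x,y}$. So $\E\rho$ is the distribution of the total traversal numbers under $\sum_{\text{pairings}}\mu^{x_i,x_j}\otimes\mu^{x_k,x_l}\otimes\PP$.

Now take expectations in (\ref{switch}) and sum against $h^{\otimes4}$. We get
$3\E(\langle\xi(h)^2\rangle^2)\geq3G_X(h,h)^2+6J_X(h)$, which proves the following.

\begin{proposition}\label{ineq}
For every $h\geq0$, $\ \Var\E\big(\xi(h)^2\,\big|\,|\xi|\big)\geq2J_X(h)$.
\end{proposition}

\subsection{Cable system}

Replace each link, including the links to the cemetery point, by an interval whose length is its resistance. Then $\xi$ extends to a continuous Gaussian field $\widetilde\xi$, and the bridges extend to continuous paths. Let $K_k$ be the closures of the components of $\{\widetilde\xi\neq0\}$. We use two facts from \cite{Lu1}.

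First, given $|\widetilde\xi|$, the signs of the components are independent and uniform. Second, let $A$ be a fixed compact connected set and $A^+$ its union with the $K_k$ which meet it. Given $A^+$ and the field on it, the field outside $A^+$ is the free field with zero boundary values. Its covariance is the mass of the bridges avoiding $A^+$.

Let $\widetilde J_X(h)$ be the mass, under $\mu^h\otimes\mu^h\otimes\PP$, of the event that the two continuous paths meet each other or meet a common $K_k$. The next identity is in the spirit of \cite{We2}.

\begin{proposition}\label{cable}
$\Var\E\big(\xi(h)^2\,\big|\,|\widetilde\xi|\big)=2\widetilde J_X(h)$.
\end{proposition}

Proof: Set $n_k=\sum_{x\in K_k\cap X}h_x|\xi^x|$, $S=\E\sum n_k^4$ and $T=\E\sum_{j\neq k}n_j^2n_k^2$. The conditional expectation is $\sum n_k^2$, and its second moment is $S+T$. Computing $\E\xi(h)^4$ with the signs gives $3G_X(h,h)^2=S+3T$.

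Given the field on $A^+$, the expectation of $\sum_{K_j\cap A=\emptyset}n_j^2$ is the $\mu^h$-mass of the paths avoiding $A^+$. Apply this first to the points of $X$, and then to the range of $\gamma$:
\[
T=\E\sum_kn_k^2\,\mu^h(\gamma\cap K_k=\emptyset)=\int\mu^h(d\gamma)\,\E\sum_{K_k\cap\gamma=\emptyset}n_k^2=G_X(h,h)^2-\widetilde J_X(h).
\]
Therefore $S+T=3G_X(h,h)^2-2T=G_X(h,h)^2+2\widetilde J_X(h)$. \qed

\section{Brownian loops and the associated Gaussian field}

\subsection{Definitions and known results}

Let $D$ be a bounded simply connected planar domain. Brownian motion has generator $\Delta$ and is killed on $\partial D$, so that its Green function satisfies $G(x,y)\sim\frac1{2\pi}\log\frac1{|x-y|}$. If $\PP^{x,y}_T$ is the non normalized law of the bridge of duration $T$, we set
\[
\mu^{x,y}=\int_0^\infty\PP_T^{x,y}dT,\qquad \mu^{f,g}=\iint f(x)g(y)\mu^{x,y}dx\,dy,\qquad \mu^f=\mu^{f,f}.
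\]
The mass of $\mu^{f,g}$ is denoted $G(f,g)$. The loop measure $\mu$ is induced by $\iint\PP_T^{x,x}\frac{dT}Tdx$, and $\LL_\alpha$ is the Poisson process of intensity $\alpha\mu$ \cite{LW}. The occupation measure of a path $\gamma$ is $\widehat\gamma$. The centered occupation field $\widetilde\LL_\alpha$ is the compensated sum of the occupation measures of the loops.

A \textsl{cluster} is the union of all the loops joined to a given loop by chains. Its closure is a \textsl{closed cluster}. Let $K_1,K_2,\dots$ be the closed clusters of $\LL_{1/2}$, ordered by decreasing diameter, and let $\KK$ be the $\sigma$-field they generate. All $\sigma$-fields are completed. We rely on the following results.

\medskip

\textbf{(A)} (\cite[Theorems 1 and 2]{ALS}, which build on \cite{SW,ALS1}.) The $K_k$ are disjoint compact subsets of $D$ whose diameters tend to $0$. Each $K_k$ is the support of its Minkowski content
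\[
\nu_k=\lim_{r\to0}\tfrac12|\log r|^{1/2}1_{\{\operatorname{dist}(x,K_k)\leq r\}}dx.
\]
If the $\sigma_k$ are independent uniform signs, independent of the loops, then $\phi=\sum\sigma_k\nu_k$ is the real Gaussian field with covariance $G$. The sequence $(K_k,\sigma_k)$ is a measurable function of $\phi$.

\medskip

\textbf{(B)} (\cite{QW,ALS1,JLQ}; see also the account in \cite[Section 2.1]{LQW}.) In this coupling the Wick square $W=\wick{\phi^2}$ equals $2\widetilde\LL_{1/2}$.

\medskip

\textbf{(C)} (\cite[Theorem 3]{ALS}, which builds on \cite{Lu2}; we need it only when $D$ is a square.) The free fields on the cable systems of $D\cap2^{-n}\mathbb Z^2$ can be coupled with $\phi$ so that they converge to $\phi$ and, for each $k$, the closed sign component with the $k$-th largest diameter converges to $K_k$, in probability for the Hausdorff distance.

\subsection{Inversion of the isomorphism}

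\begin{theorem}\label{main}
a) The centered occupation field $\widetilde\LL_{1/2}=\frac12\wick{\phi^2}$ generates the $\sigma$-field $\KK$. In particular the closed clusters $K_k$, the measures $\nu_k$ and the $\mathrm{CLE}_4$ formed by the outermost cluster boundaries are measurable functions of the Wick square.

b) Given $\wick{\phi^2}$, the field $\phi$ is the sum of the measures $\nu_k$, which are then known, multiplied by independent uniform signs. The map
\[
\phi\longmapsto\big(\tfrac12\wick{\phi^2},\ (\sigma_k)_{k\geq1}\big)
\]
is an isomorphism of probability spaces, modulo null sets, from the law of the free field onto the product of the law of $\widetilde\LL_{1/2}$ and the uniform law on $\{\pm1\}^{\mathbb N}$.

c) For nonnegative $f,g\in C_c^\infty(D)$, the distribution of $\widetilde\LL_{1/2}+\widehat\gamma$ under $\PP\otimes\mu^{f,g}$ has density $\sum_k\nu_k(f)\nu_k(g)$ with respect to the law of $\widetilde\LL_{1/2}$.
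\end{theorem}

The proof ends in Section \ref{recon}. A conformal map $\psi$ sends the Poisson process of loops to the one of the image domain, up to a time change \cite{LW}. The new centered occupation field is $f\mapsto\widetilde\LL_\alpha(|\psi'|^2f\circ\psi)$, which generates the same $\sigma$-field. So a) is conformally invariant, and \emph{in Sections \ref{upper} to \ref{discs} we take $D=(0,1)^2$}.

We fix a nonzero $f\geq0$ in $C_c^\infty(D)$. Let $J(f)$ be the mass, under $\mu^f\otimes\mu^f\otimes\PP$, of the event that $\gamma$ and $\gamma'$ meet each other or meet a common $K_k$. We will prove
\begin{equation}\label{goal}
\Var\E(\phi(f)^2|\KK)\ \leq\ 2J(f)\ \leq\ \Var\E(\phi(f)^2|W).
\end{equation}

\subsection{Two properties of Brownian paths}

Here ``almost every path'' refers to $\mu+\mu^f$. We denote by $\gamma^\varepsilon$ the $\varepsilon$-neighbourhood of the range of $\gamma$, and by $|\cdot|$ the area.

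\begin{proposition}\label{paths}
i) Let $A$ be a connected Borel set with more than one point. Almost every path which meets $\overline A$ meets $A$.

ii) Any sequence $\varepsilon\to0$ has a subsequence along which
\[
\liminf\ (\log\varepsilon)^2\,|\gamma^\varepsilon\cap\gamma'^{\,\varepsilon}|>0
\]
for almost every pair of intersecting paths $\gamma,\gamma'$.
\end{proposition}

Proof: Given its starting point and duration, the law of a path under $\mu^f$ is absolutely continuous with respect to Wiener measure. The same holds for the first half of a based loop and for its reversed second half. So it is enough to consider Brownian motions $B[0,s]$, $B'[0,s']$ in the plane, for almost all $s,s'$.

i) For almost all $s$, the hitting time of $\overline A$ is a.s.\ different from $s$. Just after this time, $B$ makes arbitrarily small circuits around the hitting point. The set $A$ has points inside and outside a small circuit, so it meets it.

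ii) By Le Gall's theorem \cite{LG}, $(\log\varepsilon)^2|B[0,s]^\varepsilon\cap B'[0,s']^\varepsilon|$ converges in probability to a positive multiple of the intersection local time $I_s$. We must check that $I_s>0$ a.s.\ when the paths meet. Given $B'$, $I$ is the continuous additive functional of $B$ associated with the occupation measure $m$ of $B'[0,s']$ (cf.\ \cite{BK}). By the strong Markov property, it suffices to show that $I$ increases immediately when $B$ starts from any point $z$ of $B'[0,s']$.

Almost surely, $m$ gives mass at most $c_1\rho$ to every disc of radius $\rho$. By H\"older continuity of $B'$, it gives mass at least $c_2\rho^3$ to the disc of center $z$ and radius $\rho\leq1$. Restrict $m$ to this disc and normalize it. For small $\rho$, its Green potential in the concentric disc of radius $\sqrt\rho$ is at least $\frac1{4\pi}\log\frac1\rho$ at $z$. It is everywhere at most
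\[
\int_0^1\min\Big(1,\frac{c_1u}{c_2\rho^3}\Big)\frac{du}u\leq4\log\frac1\rho .
\]
Consider the associated additive functional at the exit time of the larger disc. Its mean is the potential at $z$. By Kac's formula, its second moment is at most twice the square of the supremum of the potential. Hence $I$ is positive at that time with a probability bounded below as $\rho\to0$. Blumenthal's zero-one law concludes. \qed

\section{Conditioning on the clusters}\label{upper}

\begin{proposition}\label{up}
$\Var\E(\phi(f)^2|\KK)\leq2J(f)$.
\end{proposition}

Proof: Take $X_n=D\cap2^{-n}\mathbb Z^2$ with unit conductances and killing on $\partial D$, and $h_n=4^{-n}f$. In the coupling (C), denote the fields by $\xi_n$ and their closed components by $K^n_k$. The Gaussian variables $\xi_n(h_n)$ converge to $\phi(f)$ in probability, hence in $L^4$. Let $\Theta$ be a bounded continuous function of finitely many compact sets. By Proposition \ref{cable} and the Cauchy--Schwarz inequality,
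\begin{align*}
\Cov(\phi(f)^2,\Theta(K_1,\dots,K_k))^2&=\lim\Cov(\xi_n(h_n)^2,\Theta(K^n_1,\dots,K^n_k))^2\\
&\leq2\limsup\widetilde J_{X_n}(h_n)\ \Var\Theta(K_1,\dots,K_k).
\end{align*}
Such variables are dense in $L^2(\KK)$. It remains to see that $\limsup\widetilde J_{X_n}(h_n)\leq J(f)$.

By the invariance principle, the distribution of the range under the finite measure $\mu^{h_n}$ converges weakly to the one under $\mu^f$. After normalizing, we may assume by Skorokhod's theorem that the ranges of the two paths and all the $K_k^n$ converge almost surely. Suppose that the limits $\gamma,\gamma'$ are at distance $\delta>0$ and that no $K_k$ meets both. Choose $k_0$ such that $K_{k_0}$ has diameter less than $\delta/2$. For large $n$, the approximating paths are disjoint and none of $K_1^n,\dots,K^n_{k_0}$ meets both. The other components are too small to do so. Fatou's lemma gives the result. \qed

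\section{Sparse observations of the modulus}\label{sparse}

Let $t$ be a large integer, and set
\[
n=t^3,\qquad d=t^{-20},\qquad r=t^{-40}.
\]
Constants $c$ do not depend on $t$, and $\|\cdot\|$ is the norm of $L^2(D)$. If $x$ is at distance at least $3d$ from $\partial D$, let $a(x)$ be the average of $\phi$ on the circle of center $x$ and radius $r$, and let $w(x)$ be the average of $W$ on the corresponding disc. Otherwise set $a(x)=w(x)=0$. Put $b=a^2-\E a^2$. The variables $a(x)^2$, $b(x)$ and $w(x)$ are $O(\log t)$ in every $L^p$, $p<\infty$, uniformly in $x$.

Take uniform points $x_1,\dots,x_n$ in $D$ and standard normal variables $N_1,\dots,N_n$, all independent and independent of $\phi$. Define
\[
U_i=a(x_i)+\sqrt t\,N_i,\qquad Y_i=(x_i,|U_i|/\sqrt t),\qquad Y=(Y_1,\dots,Y_n).
\]

\begin{proposition}\label{info}
For every square integrable function $F$ of $\phi$,
\[
\limsup_{t\to\infty}\Var\E(F|Y)\leq\Var\E(F|W).
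\]
\end{proposition}

We will add noisy observations of $W$, after which $Y$ brings almost nothing new. The choice of their number by a telescoping sum is the ``pinning'' argument of \cite{Mo}. Entropy is used to control a test function depending on the observations, as in \cite{RZ}.

\medskip

Proof: By density and an affine change, we may assume that $F$ takes finitely many values, all in $[0,1]$. Let $\overline w$ be $w$ truncated to $[-t,t]$. For $1\leq j\leq t^4$ let $Z_j=(z_j,S_j)$, where $z_j$ is uniform in $D$ and $S_j=\pm1$ has conditional mean $\overline w(z_j)/t$. Given $\phi$, all the $Y_i$ and $Z_j$ are independent. Set
\[
\GG_{i,j}=\sigma(Y_1,\dots,Y_i,Z_1,\dots,Z_j),\qquad F_{i,j}=\E(F|\GG_{i,j}).
\]
The conditional law of the $Z_j$ given $\phi$ depends only on $W$. Therefore $\Var F_{0,j}\leq\Var\E(F|W)$. Also $\Var\E(F|Y)\leq\Var F_{n,j}$. It is thus enough to find $j=j(t)$ such that $\E(F_{n,j}-F_{0,j})^2\to0$.

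\medskip

\textsl{The effect of one $Y_i$.} Let $q$ be the law of $(x_1,|N_1|)$. Given $\phi$, the density of $Y_i$ with respect to $q$ is
\[
p(x,y)=e^{-a(x)^2/2t}\cosh\Big(\frac{a(x)y}{\sqrt t}\Big)=1+\frac{a(x)^2}{2t}(y^2-1)+R(x,y).
\]
For fixed $x$, these three terms are orthogonal in $y$ (Hermite expansion). The squared norm of the last one is $\cosh(a^2/t)-1-a^4/2t^2$. Hence $\E\int R^2dq\leq c(\log t/t)^4$. Writing $\GG=\GG_{i,j}$, Bayes' formula gives
\[
\E(F_{i+1,j}-F_{i,j})^2=\E\int\frac{\Cov(F,p|\GG)^2}{\E(p|\GG)}\,dq .
\]
The integrand is at most $\E(p|\GG)$. Since $p\geq1-a^2/2t$, the event $\E(p|\GG)<\frac12$ implies $\E(a^2|\GG)>t$. This has probability at most $\E a^8/t^4\leq c(\log t/t)^4$. Outside this event, bound the denominator below by $\frac12$ and use orthogonality. We obtain
\begin{equation}\label{oneY}
\E(F_{i+1,j}-F_{i,j})^2\leq t^{-2}\,\E\|\Cov(F,b|\GG_{i,j})\|^2+c(\log t/t)^4 .
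\end{equation}
We now split $b$ into $\overline w$, $w-\overline w$ and $v=b-w$.

\medskip

\textsl{The terms $\overline w$ and $w-\overline w$.} The value of $t^{-1}\Cov(F,\overline w(z)|\GG_{i,j})$ at $z=z_{j+1}$ is $\E((F_{i,j+1}-F_{i,j})S_{j+1}|\GG_{i,j},z_{j+1})$. Hence
\[
\E\|\Cov(F,\overline w|\GG_{i,j})\|^2\leq t^2\,\E(F_{i,j+1}-F_{i,j})^2 .
\]
For each $i$, the sum of the right hand side over $0\le j<t^4$ is at most $t^2$. So there is a $j$, which we now fix, such that
\begin{equation}\label{pin}
\sum_{0\le i<n}\E\|\Cov(F,\overline w|\GG_{i,j})\|^2\leq nt^2/t^4=t .
\end{equation}
Moreover, as $(w-\overline w)^2\leq w^4/t^2$,
\begin{equation}\label{trunc}
\E\|\Cov(F,w-\overline w|\GG_{i,j})\|^2\leq c\,t^{-2}\log^4t .
\end{equation}

\medskip

\textsl{The term $v$.} Let $x,y$ be at distance at least $3d$ from each other and from $\partial D$. By Harnack's inequality, $G(z,z')=G(x,y)(1+O(r/d))$ when $|z-x|\le r$ and $|z'-y|\leq r$. Note that $r/d=d$. By Wick's formula, the covariance of $b(x)$ or $w(x)$ with $b(y)$ or $w(y)$ equals $2G(x,y)^2(1+O(d))$ in all four cases. So $|\E v(x)v(y)|\leq c\,d\,G(x,y)^2$. For $|x-y|<3d$ we use the bound $c\log^2t$. Thus $\sup_x\int|\E v(x)v(y)|dy\leq cd$, and
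\[
\E\Big(\int uv\Big)^2\leq cd\qquad\text{for every deterministic }u\text{ with }\|u\|\leq1 .
\]
The variable $\int uv$ belongs to the second Wiener chaos. It therefore has exponential moments at the scale of its $L^2$ norm \cite[Chapter 6]{Ja}: for some $\eta\leq c\sqrt d=ct^{-10}$ and all such $u$,
\[
\E\exp\Big(\eta^{-1}\int uv\Big)\leq2 .
\]

Let $O$ be the observation made of $F$, $Y$ and all the $Z_j$. Its mutual information $H$ with $\phi$ is at most the mean relative entropy of its conditional law with respect to any fixed law. Take $q$ for each $Y_i$, and uniform laws for $F$ and the $Z_j$. This gives
\[
H\leq c+n\sup_x\E a(x)^2/2t+t^4\log2\leq ct^4 .
\]
Set $v_O=\E(v|O)$ and $u_O=v_O/\|v_O\|$, with $0/0=0$. Recall the entropy inequality $\int\Psi\,d\pi\leq\operatorname{Ent}(\pi|\pi')+\log\int e^\Psi d\pi'$. Apply it to the law of $(\phi,O)$ and the product of its marginals, with $\Psi=\eta^{-1}\int u_Ov$. We get
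\[
\E\|v_O\|=\E\int u_Ov\leq\eta(H+\log2)\leq ct^{-6}.
\]
Also $\E\|v_O\|^3\leq\E\|v\|^3\leq c\log^3t$. By the Cauchy--Schwarz inequality, $\E\|v_O\|^2\leq ct^{-3}\log^{3/2}t$. Since $O$ determines $F$ and $\GG_{i,j}$,
\begin{equation}\label{rest}
\E\|\Cov(F,v|\GG_{i,j})\|^2=\E\|\Cov(F,v_O|\GG_{i,j})\|^2\leq ct^{-3}\log^{3/2}t .
\end{equation}

Finally sum (\ref{oneY}) over $0\le i<n=t^3$, and use (\ref{pin}), (\ref{trunc}) and (\ref{rest}). This yields $\E(F_{n,j}-F_{0,j})^2\leq ct^{-1}\log^4t$. \qed

\section{Trace on small discs}\label{discs}

We keep the notation of Section \ref{sparse}. Set $\varepsilon=re^{-2\pi t}$, and let $t\to\infty$ along a subsequence given by Proposition \ref{paths} ii). Let $B_i$ be the closed disc of center $x_i$ and radius $\varepsilon$, and $B_i^*$ the concentric open disc of radius $d$.

Call the configuration $(x_i)$ \textsl{good} if the points are at distance at least $3d$ from each other and from $\partial D$. This has probability tending to $1$. In the first two subsections we fix a good configuration, and all estimates are uniform in it.

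Set $\theta=e^{-t}$, and write $A\approx A'$ if $e^{-\theta}A'\leq A\leq e^\theta A'$. By Harnack's inequality, for large $t$,
\begin{equation}\label{harnack}
u(z)\approx u(z')\quad\text{if }z,z'\in B_i\text{ and }u\geq0\text{ is harmonic in }B_i^* .
\end{equation}

\subsection{The energy and its Gaussian field}

Let $g_i$ be equal to $1$ on $B_i$, to $0$ on the other discs and on $\partial D$, and harmonic elsewhere. Define an energy on $X=\{1,\dots,n\}$ by
\[
(M_\lambda-C)_{i,j}=\int_D\nabla g_i\cdot\nabla g_j .
\]
This matrix is positive definite. In $D$, the measure $-\Delta g_i$ consists of a positive measure $e_i$ of mass $\lambda_i$ on $\partial B_i$ and of a negative measure of mass $-C_{i,j}$ on each other circle $\partial B_j$. As $\sum g_j$ is superharmonic, $\kappa\geq0$. So Section \ref{finite} applies. Comparison with the annulus $B_i^*\setminus B_i$ gives $\lambda_i\leq2\pi/\log(d/\varepsilon)\leq1/t$.

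Given the points, $U=(U_i)$ is a centered Gaussian vector. By the mean value property and the choice of $\varepsilon$, its covariance $\Gamma_{j,k}\leq2t$ is the average of $G(\cdot,x_k)$ on $\partial B_j$. Moreover $G(\cdot,x_k)\approx\Gamma_{j,k}$ on $\partial B_j$. For $j\neq k$ this is (\ref{harnack}). For $j=k$, apply (\ref{harnack}) to the positive harmonic function $G(z,x_k)+\frac1{2\pi}\log(|z-x_k|/\varepsilon)$. Since $\Delta g_i$ has total variation at most $2/t$,
\[
\delta_{i,k}=g_i(x_k)=-\int G(z,x_k)\,\Delta g_i(dz)=[(M_\lambda-C)\Gamma]_{i,k}+O(\theta).
\]
The eigenvalues of $G_X^{-1}\Gamma$ are therefore $1+O(n\theta)$. As $\theta$ is exponentially small and $n=t^3$, we have shown:

\begin{proposition}\label{tv}
The total variation distance between the laws of $U$ and $\xi$ tends to $0$, and $\Gamma=(1+o(1))G_X$ as quadratic forms.
\end{proposition}

\subsection{Itineraries}

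The \textsl{itinerary} of a path is the sequence of the indices of the discs $B_i$ it visits, consecutive repetitions being erased. For a loop it is a cyclic sequence. Let $f_t$ be equal to $0$ on $\bigcup B_i^*$ and to $f$ elsewhere, and set $h_i=\int f_tg_i$.

\begin{proposition}\label{itin}
A discrete path with $k\geq1$ terms has a mass, as an itinerary under $\mu^{f_t}$, at most $e^{k\theta}$ times its mass under $\mu^h$. A discrete loop with $k\geq2$ terms has a mass, as an itinerary under $\mu$, at most $e^{k\theta}$ times its mass under $\mu_X$.
\end{proposition}

Proof: Let $D_i=D\setminus\bigcup_{j\neq i}B_j$, with Green function $G_i$ and Poisson kernel $H_i$. For $j\neq i$, let $u_{i,j}(z)$ be the probability of leaving $D_i$ through $B_j$, starting from $z$. This function is harmonic in $D_i$ and $g_i$ vanishes outside $D_i$. Hence
\[
0=\int\nabla g_i\cdot\nabla u_{i,j}=\int u_{i,j}\,de_i-C_{i,j}.
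\]
Also $g_i=G_ie_i$, so that $\int G_if_t\,de_i=h_i$. By (\ref{harnack}),
\begin{equation}\label{step}
u_{i,j}\approx P^i_j\quad\text{and}\quad G_if_t\approx h_i/\lambda_i\qquad\text{on }B_i .
\end{equation}
Starting from $f_t(x)dx$, the mass of the Brownian paths whose first disc is $B_i$ is $h_i$. By the strong Markov property and (\ref{step}), the itinerary $(i_1,\dots,i_k)$ has $\mu^{f_t}$-mass at most
$e^{k\theta}h_{i_1}P^{i_1}_{i_2}\cdots P^{i_{k-1}}_{i_k}h_{i_k}/\lambda_{i_k}$.
This is the first assertion.

Cut a loop into steps at the times when it reaches a disc different from the last one visited. Let $N$ be the number of steps starting from which its whole itinerary reads $(i_1,\dots,i_k)$. Then, with $z_{k+1}=z_1$,
\begin{equation}\label{trace}
\mu(N)=\int_{\partial B_{i_1}\times\dots\times\partial B_{i_k}}\ \prod_{m=1}^kH_{i_m}(z_m,z_{m+1})\,dz_m .
\end{equation}
To check this classical formula, choose a base point according to Lebesgue measure in time. This turns $\mu$ into $\int\mu^{z,z}dz$. So $\mu(N)$ is the integral of $1/\tau$ on the based loops whose itinerary, read from the step containing the base point, is $(i_1,\dots,i_k)$, where $\tau$ is the duration of that step. Apply the strong Markov property at the $k$ cutting times. The last piece is a bridge from $z_1$ to $z$ in $D_{i_1}$. The first piece goes from $z$ to its exit point $z_2$ from $D_{i_1}$. Joining them and integrating in $z$ gives the measure of Brownian paths from $z_1$ leaving $D_{i_1}$ at $z_2$, multiplied by $\tau$. The factors $\tau$ cancel and (\ref{trace}) follows.

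By (\ref{harnack}), each factor $H_{i_m}(z_m,z_{m+1})$ is at most $e^\theta$ times its average in $z_m$ under $e_{i_m}/\lambda_{i_m}$. This gives $\mu(N)\leq e^{k\theta}P^{i_1}_{i_2}\cdots P^{i_k}_{i_1}=e^{k\theta}\mu_X(N)$. Since $N$ is a constant multiple of the indicator of the given discrete loop, the second assertion follows. \qed

\subsection{Passage to the limit}

The points $x_i$ are now random again. If the configuration is not good, we set $h=0$ and $G_X(h,h)=J_X(h)=0$.

\begin{proposition}\label{limit}
i) $\liminf\E J_X(h)\geq J(f)$.

ii) $U(h)=\sum h_iU_i$ converges to $\phi(f)$ in $L^4$.
\end{proposition}

Proof: Two given paths $\gamma,\gamma'$ hit a common disc as soon as some $x_i$ lies in $\gamma^\varepsilon\cap\gamma'^{\,\varepsilon}$. We have $n=t^3$, while $(\log\varepsilon)^2$ is of order $t^2$. By Proposition \ref{paths} ii), for almost every intersecting pair,
\begin{equation}\label{common}
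\PP(\gamma\text{ and }\gamma'\text{ hit a common disc})\to1 .
\end{equation}
By Fubini's theorem, almost every single path also hits a disc with probability tending to $1$.

i) Consider $\gamma,\gamma'$ and the Brownian loops under $\mu^f\otimes\mu^f\otimes\PP$. Keep each of them independently with probability $e^{-k\theta}$, where $k$ is the length of its itinerary. Discard also $\gamma$ or $\gamma'$ if it has an endpoint in $\bigcup B_i^*$. By Proposition \ref{itin}, the nonempty itineraries of kept bridges have a distribution dominated by $\mu^h$. The itineraries of the kept loops visiting at least two discs form a Poisson process of intensity at most $\frac12\mu_X$.

Hence, for a good configuration, $J_X(h)$ is at least the mass of the following event: there is a finite sequence of kept paths, from $\gamma$ to $\gamma'$, in which consecutive terms hit a common disc. (A loop visiting only one disc can be removed from such a sequence.)

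By Proposition \ref{paths} i), almost everywhere on the event defining $J(f)$ there is a chain from $\gamma$ to $\gamma'$ through Brownian loops. Fix one; it does not depend on $t$. By (\ref{common}) and the Mecke formula, all its consecutive terms hit common discs with probability tending to $1$. Each step of an itinerary covers a distance at least $d$. By H\"older continuity, the itineraries in this chain thus have length $O(d^{-3})=o(1/\theta)$. The four endpoints avoid $\bigcup B_i^*$ with probability $1-O(nd^2)$. So the whole chain is kept with probability tending to $1$, and Fatou's lemma gives i).

ii) Condition on a good configuration. Letting $u$ range over the span of the $g_i$,
\[
G_X(h,h)=\sup_u\Big(2\int f_tu-\int|\nabla u|^2\Big)\leq G(f_t,f_t)\leq G(f,f).
\]
By Proposition \ref{tv}, the variance of $U(h)$ is at most $G(f,f)+o(1)$. Next, $Gf$ is uniformly continuous and $\sum h_i\leq\int f$. Using the Markov property at the hitting time of $\bigcup B_i$,
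\[
\Cov(U(h),\phi(f))=\sum h_i\,Gf(x_i)+o(1)=\mu^{f_t,f}(\gamma\text{ hits a disc})+o(1).
\]
The average of the right hand side over the points tends to $G(f,f)$. Hence $U(h)\to\phi(f)$ in $L^2$. Given the points, the difference is Gaussian with bounded variance, so the convergence holds in $L^4$. \qed

\begin{proposition}\label{low}
$\Var\E(\phi(f)^2|W)\geq2J(f)$.
\end{proposition}

Proof: For a bounded variable $F$ and any variable $V$, $\E(\E(F|V)^2)$ is the supremum of $\E(2Fu(V)-u(V)^2)$ over the functions $u$ with the same bound as $F$. It is therefore uniformly continuous in the law of $(F,V)$ for total variation. Given the points, $U(h)$ and $\xi(h)$ are Gaussian with bounded variances, so their squares can be truncated with a uniformly small error in $L^2$. Propositions \ref{tv} and \ref{ineq} now give
\[
\E\big(\E(U(h)^2|Y)^2\big)\geq\E\big(G_X(h,h)^2+2J_X(h)\big)-o(1).
\]
By Proposition \ref{limit} ii), we can replace $U(h)^2$ by $\phi(f)^2$ on the left, and
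$\E G_X(h,h)^2=\frac13\E U(h)^4+o(1)\to G(f,f)^2$.
By Proposition \ref{limit} i), it follows that $\liminf\Var\E(\phi(f)^2|Y)\geq2J(f)$. Proposition \ref{info} concludes. \qed

\section{Reconstruction of the field}\label{recon}

We can now prove Theorem \ref{main}. The field $W$ is a function of $(K_k,\sigma_k)$. By (B) it is also a function of the loops, which are independent of the signs. Integrating out the signs shows that $W$ is $\KK$-measurable.

Set $Q(f,g)=\sum_k\nu_k(f)\nu_k(g)$. By (A), $Q(f,g)=\E(\phi(f)\phi(g)|\KK)$. Propositions \ref{up} and \ref{low} give (\ref{goal}), hence
\[
\Var Q(f,f)\leq\Var\E(Q(f,f)|W).
\]
This forces $Q(f,f)$ to be $W$-measurable, for every nonnegative $f\in C_c^\infty(D)$. By polarization, the Radon measure $\sum_k\nu_k\otimes\nu_k$ on $D\times D$ is $W$-measurable.

The support of $\nu_k$ is $K_k$, and the diameters tend to $0$. So a pair of distinct points lies in the support of $\sum\nu_k\otimes\nu_k$ if and only if both points lie in the same $K_k$. Since the $K_k$ are disjoint and none is reduced to a point, this measure determines them. Thus two copies of $(K_k)$ which are conditionally independent given $W$ coincide a.s. This proves a) in the square, hence in every $D$.

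The signs are independent of $\KK=\sigma(W)$. The pair $(W,(\sigma_k))$ is a function of $\phi$ by (A). Conversely $\phi=\sum\sigma_k\nu_k$ is a function of this pair by a). This proves b).

Finally, Dynkin's isomorphism (cf.\ \cite{Dy,LJ,LJ2}) states that, for bounded $F$,
\[
\int\E F(\widetilde\LL_{1/2}+\widehat\gamma)\,\mu^{f,g}(d\gamma)=\E\big(\phi(f)\phi(g)F(\tfrac12W)\big).
\]
The density in c) is therefore $\E(\phi(f)\phi(g)|W)$, which equals $Q(f,g)$ by a). \qed

The complex field of \cite{LJ} is recovered as follows. Give each loop of $\LL_1$ one of two colours by a fair coin. This yields two independent copies $\LL',\LL''$ of $\LL_{1/2}$, and the theorem applies to each of them.

\begin{corollary}
The two occupation fields $\widetilde{\LL'}$ and $\widetilde{\LL''}$ determine the measures $\nu'_k$ and $\nu''_k$. With independent uniform signs, $\Phi=\sum\sigma'_k\nu'_k+i\sum\sigma''_k\nu''_k$ is the complex Gaussian field of covariance $2G$, and $\frac12\wick{\Phi\overline\Phi}=\widetilde\LL_1$ almost surely. Given the Wick squares of its real and imaginary parts, the only randomness left in $\Phi$ is that of the signs.
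\end{corollary}

\section{The case of general intensities}

\begin{theorem}\label{all}
For every $\alpha>0$, the collection of closed clusters of $\LL_\alpha$ is a measurable function of the centered occupation field $\widetilde\LL_\alpha$.
\end{theorem}

By \cite{SW}, there is a single dense cluster if $\alpha>\frac12$. If $\alpha\leq\frac12$, only finitely many clusters have a diameter exceeding a given positive number. We may thus assume $\alpha<\frac12$. We complete the loops to intensity $\frac12$, a device used in \cite{Lu2} for another purpose.

Let $A$ be an open disc with closure in $D$, or the range of a loop in $D$. For a family of loops $\LL$, let $A(\LL)$ be the closure of the union of $A$ and of the clusters which meet it. We need two facts, valid for intensities at most $\frac12$.

\medskip

\textsl{First fact: given the loops of $\LL_\alpha$ joined to $A$ by a chain, the others form the Poisson process of loops of $D\setminus A(\LL_\alpha)$.} Discover the loops meeting $A$, then the loops meeting those, and so on. The remaining loops form a Poisson process, with intensity restricted to the loops avoiding the discovered set. That set is connected, so Proposition \ref{paths} i) allows us to replace it by its closure.

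\medskip

\textsl{Second fact: in a domain conformally equivalent to a disc or to an annulus $\{\rho<|z|<1\}$, $\rho>0$, the union of the clusters meeting a compact set is a.s.\ relatively compact.} In the disc this follows from (A) and monotonicity in $\alpha$. By restriction, in the annulus this union stays away from the outer circle. By the inversion $z\mapsto\rho/z$, it also stays away from the inner one.

\medskip

So $A(\LL_\alpha)$ is a compact connected subset of $D$, and the second fact applies to each component of its complement. Taking for $A$ a loop of the process, by the Mecke formula, we see that distinct closed clusters are disjoint.

\begin{proposition}\label{stable}
Let $\LL=\LL_\alpha$, and let $\LL'$ be independent with intensity $(\frac12-\alpha)\mu$. Almost surely, for all $\eta>0$, the conditional probability given $\LL$ that $A(\LL\cup\LL')$ lies within distance $\eta$ of $A(\LL)$ is positive.
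\end{proposition}

Proof: Condition on the loops of $\LL$ joined to $A$, and set $K=A(\LL)$. We may assume $\eta<\operatorname{dist}(K,\partial D)$. By the first fact, the loops of $\LL\cup\LL'$ avoiding $K$ form a Poisson process $\mathcal M$ of intensity $\frac12$ in $D\setminus K$. Let $S$ be the compact set of points at distance $\eta$ from $K$. By the second fact, the union of $S$ and of the clusters of $\mathcal M$ meeting it is at a distance $\delta>0$ from $K$.

Given $\LL$ and $\mathcal M$, the number of loops of $\LL'$ which meet $K$ and have diameter at least $\delta$ is a Poisson variable with finite mean. It vanishes with positive probability. In that case $A$, and every loop not in $\mathcal M$, contain only points at distance less than $\delta$ from $K$. None of them can meet a cluster of $\mathcal M$ which meets $S$. So no chain starting from $A$ reaches $S$. \qed

Proof of Theorem \ref{all}: Let $\LL$ and $\LL^*$ be two copies of $\LL_\alpha$, conditionally independent given their common centered occupation field. Take $\LL'$ as above, independent of both. Then $\LL\cup\LL'$ and $\LL^*\cup\LL'$ have intensity $\frac12$ and the same centered occupation field. By Theorem \ref{main} they have the same closed clusters. An open disc $A$ meets a cluster if and only if it meets its closure, so almost surely
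\[
A(\LL^*)\subset A(\LL^*\cup\LL')=A(\LL\cup\LL').
\]
Condition on $(\LL,\LL^*)$ and apply Proposition \ref{stable}. We get $A(\LL^*)\subset A(\LL)$, and equality follows by symmetry.

This holds simultaneously for all rational discs. The closed clusters are disjoint and their diameters tend to $0$. Hence the intersection of the sets $A(\LL)$ over the rational discs containing $x$ is the closed cluster containing $x$ if there is one, and $\{x\}$ otherwise. So $\LL$ and $\LL^*$ have the same closed clusters. \qed

\begin{remark}
Three related questions are not settled here. The first is Werner's question in dimension three. The second is the conditional law of the complex field given $\wick{\Phi\overline\Phi}$ alone. The third is whether the closed clusters conversely determine the occupation field when $\alpha<\frac12$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ai} M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models. Comm. Math. Phys. 86 (1982).

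\bibitem{ALS1} J. Aru, T. Lupu, A. Sep\'ulveda, The first passage sets of the 2D Gaussian free field: convergence and isomorphisms. Comm. Math. Phys. 375 (2020).

\bibitem{ALS} J. Aru, T. Lupu, A. Sep\'ulveda, Excursion decomposition of the 2D continuum GFF. arXiv:2304.03150.

\bibitem{BK} R. Bass, D. Khoshnevisan, Intersection local times and Tanaka formulas. Ann. Inst. H. Poincar\'e Probab. Statist. 29 (1993).

\bibitem{Dy} E. B. Dynkin, Gaussian and non-Gaussian random fields associated with Markov processes. J. Funct. Anal. 55 (1984).

\bibitem{GHS} R. Griffiths, C. Hurst, S. Sherman, Concavity of magnetization of an Ising ferromagnet in a positive external field. J. Math. Phys. 11 (1970).

\bibitem{Ja} S. Janson, Gaussian Hilbert spaces. Cambridge University Press (1997).

\bibitem{JLQ} A. Jego, T. Lupu, W. Qian, Conformally invariant fields out of Brownian loop soups. arXiv:2307.10740.

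\bibitem{LW} G. Lawler, W. Werner, The Brownian loop soup. Probab. Theory Related Fields 128 (2004).

\bibitem{LG} J.-F. Le Gall, Sur la saucisse de Wiener et les points multiples du mouvement brownien. Ann. Probab. 14 (1986).

\bibitem{LJ} Y. Le Jan, Markov loops, determinants and Gaussian fields. arXiv:math/0612112.

\bibitem{LJ2} Y. Le Jan, Markov paths, loops and fields. Lecture Notes in Math. 2026, Springer (2011).

\bibitem{LQW} M. Lehmkuehler, W. Qian, W. Werner, Parity questions in critical planar Brownian loop-soups. arXiv:2403.07830.

\bibitem{Lu1} T. Lupu, From loop clusters and random interlacements to the free field. Ann. Probab. 44 (2016).

\bibitem{Lu2} T. Lupu, Convergence of the two-dimensional random walk loop-soup clusters to CLE. J. Eur. Math. Soc. 21 (2019).

\bibitem{Lu3} T. Lupu, Relation between Wick powers and excursion clusters of the 2D GFF. arXiv:2509.01797.

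\bibitem{LuW} T. Lupu, W. Werner, A note on Ising random currents, Ising-FK, loop-soups and the Gaussian free field. Electron. Commun. Probab. 21 (2016).

\bibitem{Mo} A. Montanari, Estimating random variables from random sparse observations. European Trans. Telecommun. 19 (2008).

\bibitem{QW} W. Qian, W. Werner, Decomposition of Brownian loop-soup clusters. J. Eur. Math. Soc. 21 (2019).

\bibitem{RZ} D. Russo, J. Zou, How much does your data exploration overfit? Controlling bias via information usage. IEEE Trans. Inform. Theory 66 (2020).

\bibitem{SW} S. Sheffield, W. Werner, Conformal loop ensembles: the Markovian characterization and the loop-soup construction. Ann. of Math. 176 (2012).

\bibitem{We} W. Werner, On clusters of Brownian loops in $d$ dimensions. arXiv:2002.11487.

\bibitem{We2} W. Werner, A switching identity for cable-graph loop soups and Gaussian free fields. arXiv:2502.06754.

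\end{thebibliography}

\end{document}
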